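\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amsfonts,amssymb,amsmath,mathrsfs,cite}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem*{Corollary}{Corollary}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mes}{mes}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathscr{H}}

\title{Completeness theorem for the system of quasinormal modes of the Schwarzschild black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
The quasinormal modes of the Schwarzschild black hole are shown to span a dense subspace of the energy space of a hyperboloidal slice, for scalar, electromagnetic and gravitational perturbations with any angular momentum. No contribution of the branch cut has to be added. A family of pairs of neighbouring high overtones with numbers $n$, $n+1$, $n\in\mathcal N$, is complete exactly when $\sum_{n\in\mathcal N}1/n=\infty$.
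\end{abstract}

%------------------------------------------------------------
\section{Introduction}

Our subject is the equation
\begin{equation}
\label{wave}
\phi_{tt}-\phi_{xx}+V\phi=0,\qquad V=\Bigl(1-\frac1r\Bigr)U(r),\qquad x=r+\ln(r-1)\in\RR,
\end{equation}
for perturbations of the Schwarzschild black hole of mass $1/2$. With $L=\ell(\ell+1)$, $\ell$ an integer, and $b=L-2$, the function $U$ is one of
$$
\frac{L}{r^2}+\frac{1-s^2}{r^3}\quad(s=0,1,2;\ \ell\ge s),\qquad
\frac{b^2Lr^3+3b^2r^2+9br+9}{r^3(br+3)^2}\quad(s=2;\ \ell\ge2).
$$
These are the scalar, electromagnetic, Regge--Wheeler and Zerilli potentials. In all cases $0<V\le C/(1+x^2)$.

A solution $\phi=e^{-kt}y(x)$ of frequency $\omega=-ik$ satisfies
\begin{equation}
\label{ode}
y''=(k^2+V)y.
\end{equation}
For $\re k<0$ there are solutions $J_\pm(x,k)\sim e^{\pm kx}$, $x\to\pm\infty$, and they continue analytically to the half-plane $\im k>0$. A point $k$ of the open first quadrant at which $J_+$ and $J_-$ are proportional is a {\it quasinormal value}, and $e^{-kt}J_+$ is then a {\it quasinormal mode} (QNM), see \cite{Bachelot,Leaver}. Complex conjugation gives a mirror family of modes, which we shall not need.

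The Green function of \eqref{ode} has a branch cut along $k\ge0$, responsible for the power-law tails of solutions \cite{Leaver}. For this reason the Schwarzschild QNMs are usually called incomplete \cite{Ching,Nollert96,Lestingi}: the sum of residues at the quasinormal values does not reproduce the solution. In the same sense, Warnick \cite{Warnick} found in a model problem non-zero solutions with zero projection on every QNM.

Positive results were obtained for other potentials, namely discontinuous ones \cite{Ching} and the P\"oschl--Teller potential \cite{Beyer}. For \eqref{wave} itself, the proposed decompositions supplement the QNMs by an integral over the cut \cite{Leaver,Ansorg} or by further families of modes \cite{Arnaudo}.

None of this decides whether the system of QNMs is {\it complete} in the sense of spectral theory, that is, whether finite sums of QNMs approximate arbitrary initial data. London \cite{London} raises the question of such spatial completeness for the Kerr family, in connection with the fitting of overtones to gravitational-wave signals. We know of no answer in the literature even for the non-rotating black hole. In that case the present paper gives an affirmative answer, in spite of the cut.

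The general completeness theorems for operators with discrete spectrum do not apply here, because every $k$ with $\re k>0$ gives separated solutions of finite energy (Lemma \ref{lmWeyl}). We use instead the idea by which Tumanov \cite{Tumanov} went beyond those theorems for the operator $-d^2/dx^2+cx^\alpha$. He pairs a vector orthogonal to all eigenfunctions with the Weyl solution and studies a quotient of analytic functions in one well-chosen direction of the spectral plane. There, continuation around a complex turning point gives an asymptotic formula with two exponentials. This forces the quotient to be trivial, and the vector vanishes because the Weyl solution is a closed kernel in the sense of Levin. In our problem the chosen direction is that of the cut, and the singularity $r=0$ takes the place of the turning point. The quotient is no longer entire, so the Phragm\'en--Lindel\"of step is replaced by another argument.
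\bigskip

Fix a smooth real function $h$ such that $|h'|<1$ and $h(x)-|x|$ is bounded, for instance $h=\sqrt{1+x^2}$. The hyperboloidal slice $\Sigma=\{t=h(x)\}$ joins the future horizon to future null infinity. The {\it data} of $\phi$ are the pair $(\phi,\phi_t)|_\Sigma$, regarded as functions of $x$. The energy space $\HH$, as in \cite{Jaramillo}, consists of the pairs $f=(f_0,f_1)$ with $f_0$ locally absolutely continuous and
\begin{equation}
\label{norm}
\|f\|^2=\int\limits_\RR\bigl(|f_0'|^2+V|f_0|^2+(1-h'^2)|f_1|^2\bigr)\,dx<\infty.
\end{equation}

To number the high overtones, put $D_n=\{|k-\varkappa_n|<\rho_n\}$, where
\begin{equation}
\label{kappa}
\begin{aligned}
\varkappa_n&=\frac n2+\frac14+\frac{i\ln3}{4\pi},&\rho_n&=n^{-1/4}&&\text{for }s\ne1,\\
\varkappa_n&=\frac n2+\frac{L^2}{2n}+\frac{(1+i)\sqrt\pi\,L^3}{(2n)^{3/2}},\quad&\rho_n&=n^{-7/4}&&\text{for }s=1.
\end{aligned}
\end{equation}
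We do not claim these asymptotic values as new. The first is due to Nollert \cite{Nollert93}, Motl \cite{Motl} and Motl and Neitzke \cite{MN}, the second to Casals and Ottewill \cite{CO}. They reappear below because we need the modes themselves with controlled errors. The contours and the monodromy argument used for this come from \cite{MN,Brink,CO}.

\begin{Theorem}
\label{th}
Let $V$ be any of the potentials \eqref{wave}. There is $n_0$ such that for $n\ge n_0$ the disc $D_n$ contains exactly one quasinormal value $k_n$, and the data $\Psi_n$ of the corresponding mode belong to $\HH$.

For a set $\mathcal N$ of integers $n\ge n_0$, the system $\{\Psi_n,\Psi_{n+1}\}_{n\in\mathcal N}$ is complete in $\HH$ if and only if
\begin{equation}
\label{muntz}
\sum_{n\in\mathcal N}\frac1n=\infty.
\end{equation}

In particular, the system of QNMs is complete in $\HH$, and it stays complete after any finite number of modes is removed.
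\end{Theorem}

\begin{Corollary}
Let $\phi$ be a smooth solution of \eqref{wave} in $t\ge h(x)$ with data in $\HH$. For any $\varepsilon>0$ and $N$ there is a finite sum of overtones with numbers $n\ge N$ which differs from $\phi$ by less than $\varepsilon$ in the energy norm on all the slices $t=h(x)+\tau$, $\tau\ge0$.

No bounded linear functional on $\HH$ equals $1$ on one QNM and $0$ on all the others.
\end{Corollary}

For a field without symmetry the energy space is the orthogonal sum of the spaces $\HH$ over the spherical harmonics, so the QNMs are complete there too. The theorem concerns approximation by finite sums and asserts no convergence of a series. The Annex shows that the energy norm cannot be strengthened at will. Rotating black holes are not treated.

%------------------------------------------------------------
\section{Auxiliary results}

Adding a constant to $h$ leaves \eqref{norm} unchanged and multiplies each $\Psi_n$ by a number. So we assume $|x|\le h(x)\le|x|+u_0$.

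Smooth pairs with compact support are dense in $\HH$. Indeed, $f_0'\in L_2$ gives $f_0=o(|x|^{1/2})$, hence $\chi(x/X)f\to f$ as $X\to\infty$ for a cut-off function $\chi$, and it remains to mollify.

For a piecewise smooth function $g$ with $|g'|\le1$ put
$$
\mathcal E_g[\phi]=\int\limits_\RR\bigl(|\phi_x+g'\phi_t|^2+V|\phi|^2+(1-g'^2)|\phi_t|^2\bigr)\Big|_{t=g(x)}dx.
$$
Thus $\mathcal E_h[\phi]$ is the squared norm of the data of $\phi$.

\begin{Lemma}[On the energy]
\label{lmEn}
Let $0\le g_1\le g_2$ be two such functions, and let $\phi$ be a smooth solution of \eqref{wave} in $t\ge g_1(x)$. Then $\mathcal E_{g_2}[\phi]\le\mathcal E_{g_1}[\phi]$.
\end{Lemma}
{\noindent\bf Proof.} The non-negative integrand of $\mathcal E_g$ is the restriction to the graph of $g$ of the closed form
$(|\phi_t|^2+|\phi_x|^2+V|\phi|^2)\,dx+2\re(\phi_t\overline{\phi_x})\,dt$.
Let $g=g_2$ on $[-X,X]$ and $g=\max\{g_1,\,g_2(\pm X)+X-|x|\}$ for $\pm x>X$. Then $g=g_1$ for large $|x|$, so $\mathcal E_g=\mathcal E_{g_1}$ by the Stokes formula. Now let $X\to\infty$.\qquad$\Box$
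\bigskip

For $\re k\ge0$, $k\ne0$, define solutions $Y_\pm=e^{\mp kx}m_\pm$ of \eqref{ode} by the Volterra equations
\begin{equation}
\label{volt}
m_\pm(x)=1+\int\limits_0^\infty\frac{1-e^{-2k\xi}}{2k}\,(Vm_\pm)(x\pm\xi)\,d\xi.
\end{equation}
They are continuous in $k$ and holomorphic for $\re k>0$, and
\begin{equation}
\label{mder}
m_\pm'(x)=\mp\int\limits_0^\infty e^{-2k\xi}(Vm_\pm)(x\pm\xi)\,d\xi.
\end{equation}
For $\re k>0$ these are the {\it Weyl solutions}, square integrable at $\pm\infty$ respectively. They are linearly independent, since the operator $H=-d^2/dx^2+V$ in $L_2(\RR)$ is self-adjoint and non-negative. Unlike $J_+$, they have no cut in the right half-plane.

\begin{Lemma}[On the Weyl solutions]
\label{lmWeyl}
The following holds.
\begin{itemize}
\item For $|k|\ge1$ we have $m_\pm=1+O(k^{-1})$ and $|m_\pm'|\le C/(1+\re k)$, uniformly in $x\in\RR$.
\item There is $d\in\NN$ such that $|Y_\pm|+|Y_\pm'|=O(|k|^{-d})$ for $|k|\le1$, locally uniformly in $x$.
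\item The data $\Phi_\pm(k)=e^{-kh}(Y_\pm,-kY_\pm)$ of $e^{-kt}Y_\pm$ are holomorphic $\HH$-valued functions in $\re k>0$, and $\|\Phi_\pm(k)\|\le C|k|$ for $\re k\ge1$.
\end{itemize}
\end{Lemma}
{\noindent\bf Proof.} The kernel in \eqref{volt} is bounded by $\min\{\xi,|k|^{-1}\}$. Hence $|m_\pm-1|\le\exp(\|V\|_{L_1}/|k|)-1$, which with \eqref{mder} gives the first claim. For $\pm x\ge0$ and $|k|\le1$ the Gronwall inequality gives
$$
|m_\pm(x)|\le\exp\int\limits_0^\infty\min\{\xi,|k|^{-1}\}V(\pm\xi)\,d\xi\le C|k|^{-d}.
$$
By \eqref{mder} the same bound holds for the Cauchy data at $x=0$, and the second claim follows from \eqref{ode}.

Next, $e^{-kh}Y_\pm=e^{-k(h\pm x)}m_\pm$ is bounded in $x$, and its derivative is
$$
e^{-k(h\pm x)}\bigl(m_\pm'-k(h'\pm1)m_\pm\bigr).
$$
By \eqref{mder} and the Young inequality, $\|m_\pm'\|_{L_2}\le C\sup|m_\pm|/\re k$. On the half-line $\pm x>0$ the exponential is at most $e^{-2|x|\re k}$ in modulus. On the other half-line $h\pm x$ is monotone and bounded, so $h'\pm1\in L_1\cap L_\infty$ there. This also shows that $1-h'^2\in L_1(\RR)$. Since $V\in L_1(\RR)$, the norm $\|\Phi_\pm(k)\|$ is locally bounded in $\re k>0$ and is $O(|k|)$ for $\re k\ge1$. The scalar products of $\Phi_\pm(k)$ with smooth compactly supported pairs are holomorphic, hence so is $\Phi_\pm$.\qquad$\Box$
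\bigskip

With $f\in\HH$ we associate the two holomorphic functions
\begin{equation}
\label{G}
\mathcal G_\pm(k)=\langle\Phi_\pm(k),f\rangle,\qquad\re k>0.
\end{equation}

\begin{Lemma}[On the closed kernel]
\label{lmKer}
If $\mathcal G_+\equiv\mathcal G_-\equiv0$, then $f=0$.
\end{Lemma}
{\noindent\bf Proof.} Let $w(k)=(Y_+Y_-'-Y_+'Y_-)/(2k)$. By Lemma \ref{lmWeyl}, $|w(k)|\le C(1+|k|^{-2d-1})$. Since $0<V\in L_1(\RR)$, the operator $H$ has no eigenvalues. The expansion theorem \cite[Ch.~5]{Yafaev} then states that $w(i\omega)\ne0$ for real $\omega\ne0$, and that each of the two maps
$$
\mathcal U_\pm\mathbf a=\frac1{\sqrt{2\pi}}\int\limits_{\RR_\pm}\frac{a_1(\omega)Y_+(x,i\omega)+a_2(\omega)Y_-(x,i\omega)}{w(i\omega)}\,d\omega
$$
is unitary from $L_2(\RR_\pm;\CC^2)$ onto $L_2(\RR)$ and turns multiplication by $\omega^2$ into $H$.

Take $\mathbf g(k)=(g_1,g_2)=k^{2d+1}e^{k^2}(p_1(k),p_2(k))$ with polynomials $p_1,p_2$, and put
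$$
\phi_{\mathbf g}(t,x)=\frac1{i\sqrt{2\pi}}\int\limits_{\re k=0}e^{-kt}(g_1Y_++g_2Y_-)\,dk.
$$
By Lemma \ref{lmWeyl} the integrand is continuous in the strip $0\le\re k\le2$ and has Gaussian decay there, so the contour can be moved to $\re k=2$. Thus $\phi_{\mathbf g}$ is a smooth solution whose data are a multiple of the integral of $g_1\Phi_++g_2\Phi_-$ over $\re k=2$. This integral converges in $\HH$ and is orthogonal to $f$.

At $t=0$, with $\mathbf a(\omega)=\omega w(i\omega)\mathbf g(i\omega)$,
$$
H^{1/2}\phi_{\mathbf g}=\mathcal U_+\mathbf a-\mathcal U_-\mathbf a,\qquad
i\partial_t\phi_{\mathbf g}=\mathcal U_+\mathbf a+\mathcal U_-\mathbf a.
$$
The right-hand sides define an isomorphism of $L_2(\RR;\CC^2)$ onto $L_2(\RR)\oplus L_2(\RR)$. Our vectors $\mathbf a$ are dense in $L_2(\RR;\CC^2)$, being arbitrary polynomials times a fixed bounded, exponentially decaying function which is non-zero almost everywhere. Also $\mathcal E_0[\phi]=\|H^{1/2}\phi(0)\|_{L_2}^2+\|\phi_t(0)\|_{L_2}^2$. Consequently $\inf_{\mathbf g}\mathcal E_0[\phi-\phi_{\mathbf g}]=0$ for every smooth solution $\phi$ with compactly supported Cauchy data at $t=0$. By Lemma \ref{lmEn}, the data of such a $\phi$ on $\Sigma$ are orthogonal to $f$.

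Every smooth pair supported in an interval $(-X,X)$ arises in this way. To see it, choose a smooth $\tilde h$ with $\sup|\tilde h'|<1$ and $\tilde h=h$ on $[-X,X]$, and solve \eqref{wave} in $\RR^2$ with this pair as Cauchy data on $t=\tilde h(x)$. The part $|x|\ge X$ of $\Sigma$ and the distant points of the line $t=0$ are spacelike separated from the support of the data, so the solution vanishes near them. Hence $f$ is orthogonal to a dense set.\qquad$\Box$
\bigskip

The last lemma is a variant, for the logarithmic derivative, of the classical Ahlfors--Heins theorem. Denote $K_p=\{|k-p|\le2\}$.

\begin{Lemma}[On slow variation]
\label{lmSlow}
Let $g\not\equiv0$ be bounded and holomorphic in $\re k>1$. There are $\tau\in\RR$ and a set $\mathcal P\subset\NN$ with $\sum_{p\in\mathcal P}1/p<\infty$ such that for all $p\in\NN\setminus\mathcal P$ the function $g$ has no zeros in $K_p$ and $|g'/g+\tau|\le1$ there.
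\end{Lemma}
{\noindent\bf Proof.} After a shift by $1$ we may work in $\re k>0$. The canonical factorization \cite[Ch.~II]{Garnett} gives
$$
\frac{g'(k)}{g(k)}=-\tau+\int\limits_\RR\frac{d\mu(\xi)}{(k-i\xi)^2}+\sum_\zeta\Bigl(\frac1{k-\zeta}-\frac1{k+\bar\zeta}\Bigr).
$$
Here $\tau\ge0$, $\mu$ is a positive measure with $\int(1+\xi^2)^{-1}d\mu<\infty$, and the zeros $\zeta$ satisfy the Blaschke condition $\sum\re\zeta/(1+|\zeta|^2)<\infty$.

Let $Z_j$ be the set of zeros with $|\arg\zeta|<\pi/4$ and $2^{j-1}\le|\zeta|\le2^{j+2}$, and let $N_j$ be their number with multiplicities. The Blaschke condition implies $\sum N_j2^{-j}<\infty$.

Let $2^j\le p<2^{j+1}$ with $j$ large, and $k\in K_p$. Then $|k-i\xi|\ge(p+|\xi|)/C$, and for $\zeta\notin Z_j$ we have $|k+\bar\zeta|\ge|k-\zeta|\ge(p+|\zeta|)/C$. So the term of the sum corresponding to such a $\zeta$ is at most $C\re\zeta/(p+|\zeta|)^2$. By dominated convergence, the integral and the sum of these terms tend to zero as $p\to\infty$. Moreover, $\sum_{Z_j}|k+\bar\zeta|^{-1}\le CN_j2^{-j}\to0$. Hence, uniformly in $K_p$,
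$$
\frac{g'(k)}{g(k)}+\tau=R_j(k)+o(1),\qquad R_j(k)=\sum_{\zeta\in Z_j}\frac1{k-\zeta}.
$$

The quantities $S(p)=\sum_{Z_j}(1+|p-\zeta|)^{-2}$ satisfy $\sum_pS(p)\le CN_j$. Thus $S(p)\le1/64$ for all but $CN_j$ integers $p$. For such $p$, and for $k\in K_p$, $\zeta\in Z_j$, we have $|k-\zeta|\ge(1+|p-\zeta|)/2$. So $K_p$ is free of zeros and $|R_j'|\le1/16$ in $K_p$. If, in addition, $|R_j|>1/2$ at some point of $K_p$, then $|R_j|>1/4$ on $[p,p+1]$. This happens for at most $CN_j$ integers, because
$$
\mes\{\xi\in\RR:\ |R_j(\xi)|>1/4\}\le CN_j.
$$
The last bound follows from Kolmogorov's weak type $(1,1)$ inequality for the Hilbert transform \cite[Ch.~III]{Garnett}. Indeed, for non-real $\zeta$ the function $|\im(\xi-\zeta)^{-1}|$ has integral $\pi$ and Hilbert transform $\re(\xi-\zeta)^{-1}$, and real $\zeta$ are covered by passing to the limit.

So each distant dyadic block contains at most $CN_j$ exceptional integers, and the sum of their reciprocals over all blocks is finite.\qquad$\Box$

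%------------------------------------------------------------
\section{The proof of Theorem \ref{th}}

Throughout Steps 1--3 the parameter $k$ lies in the half-strip
$$
\Pi=\{\re k>R,\ 0<\im k<1\}
$$
with $R$ large, unless stated otherwise. All $O$-terms are uniform in $\Pi$, and they may depend on the potential. We write $q=e^{2\pi ik}$, so that $e^{-2\pi}<|q|<1$.

The plan is the following. Up to a factor, $\Psi_n=\Phi_-(k_n)+c_n\Phi_+(k_n)$. If $f$ is orthogonal to $\Psi_n$, the quotient $\mathcal F=-\mathcal G_-/\mathcal G_+$ takes the value $c_n$ at $k_n$. By Lemma \ref{lmSlow}, the argument of $\mathcal F$ changes little between $k_n$ and $k_{n+1}$ for most $n$. On the other hand, continuation around $r=0$ will show that $c_{n+1}/c_n\to-1$. The only way out is $\mathcal G_\pm\equiv0$, and then $f=0$ by Lemma \ref{lmKer}.

There are four steps:
\begin{itemize}
\item {\bf Step 1}. Continuation of the potential and of $J_\pm$ to complex $x$.
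\item {\bf Step 2}. Asymptotics of the transfer matrix along a path passing the singularity.
\item {\bf Step 3}. Location of the values $k_n$ and computation of the coefficients $c_n$.
\item {\bf Step 4}. Sufficiency and necessity of the condition \eqref{muntz}.
\end{itemize}

\subsection{Step 1. Continuation to the complex domain}

We need two branches of $r(x)$, and hence of $V$. Note that all poles of $(1-1/r)U(r)$ lie on the ray $r\le0$.

{\it The main branch.} The function $x=r+\ln(r-1)$ is a Schwarz--Christoffel map of $\im r>0$ onto the half-plane $\im x>0$ slit along the ray $i\pi+(-\infty,0]$. The intervals $(-\infty,0)$, $(0,1)$ and $(1,\infty)$ go to the upper bank of the slit, its lower bank and the real axis. By reflection, $r(x)$ and $V$ are holomorphic in the plane with the two slits $\pm i\pi+(-\infty,0]$. As $x\to\infty$ in $\re x\ge0$ we have $r\sim x$, $V=O(x^{-2})$ and $V'=O(x^{-3})$.

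{\it The periodic branch.} From $(r-1)e^{r-1}=e^{x-1}$ we get the Lambert series
$$
r=1+\sum_{j\ge1}\frac{(-j)^{j-1}}{j!}e^{j(x-1)}.
$$
Since $\sum j^{j-1}e^{-j}/j!=1$, it converges for $\re x<0$, and $|r-1|<1$ there. So in the left half-plane $V$ is a holomorphic function of $e^x$, vanishing at $e^x=0$. This branch agrees with the main one for $|\im x|<\pi$. It therefore extends across the interval $(-i\pi,i\pi)$ and, by periodicity, across $(i\pi,3i\pi)$.

Put $z=x-i\pi$. Near $r=0$ we have $z=r+\ln(1-r)=-r^2/2+O(r^3)$. Hence $r$ is a holomorphic function of $z^{1/2}$,
\begin{equation}
\label{puiseux}
r=i\sqrt2\,z^{1/2}+O(z).
\end{equation}
The main branch corresponds to $|\arg z|<\pi$, and the periodic one to $-3\pi/2\le\arg z\le-\pi/2$.

Let $\gamma$ be the path in the $z$-plane which goes down the imaginary axis from $i\pi$ to $-i\pi$ and passes the origin on the right, along the semicircle $|z|=1/|k|$. On $\gamma$ we regard the main branch of $V$ as a function of $z$. We also put $\tilde V(z)=V(e^{-i\pi}z)$, where the periodic branch is taken on the right.

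\begin{Proposition}
\label{prV}
If $s\ne1$, then on $\gamma$ both $V$ and $\tilde V$ have the form
\begin{equation}
\label{typeA}
(\nu^2-1/4)z^{-2}+O(|z|^{-3/2}),
\end{equation}
with $\nu=0$ for the scalar and Zerilli potentials and $\nu=1$ for the Regge--Wheeler potential. If $s=1$, they have the form
\begin{equation}
\label{typeB}
az^{-3/2}+Q_1(z),\qquad Q_1=O(|z|^{-1/2}),\quad Q_1'=O(|z|^{-3/2}),
\end{equation}
with $a=-iL/\sqrt8$ for $V$ and $a=-L/\sqrt8$ for $\tilde V$.
\end{Proposition}
{\noindent\bf Proof.} Only a neighbourhood of $z=0$ matters. For $s\ne1$ we have $V=(4\nu^2-1)r^{-4}+O(r^{-3})$, and \eqref{puiseux} gives \eqref{typeA}. For $s=1$ we have $V=\frac{d}{dz}(-L/r)$, where $-L/r$ is a Laurent series in $z^{1/2}$ beginning with $iL(2z)^{-1/2}$. Its derivative has no term in $z^{-1}$, which gives \eqref{typeB} for $V$. The rotation $z\mapsto e^{-i\pi}z$ multiplies $z^{-3/2}$ by $-i$.\qquad$\Box$
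\bigskip

The monodromy operator $(\mathcal My)(x)=y(x+2\pi i)$ acts on the solutions of \eqref{ode} in the left half-plane. It preserves Wronskians, so $\det\mathcal M=1$.

\begin{Proposition}
\label{prJ}
We have $\mathcal MY_-=qY_-$ and $\mathcal MJ_-=q^{-1}J_-$. The continuation of $J_+$ through the first quadrant to the point $x=2\pi i$ has the form $e^{kx}m(x)$, with $m=1+O(k^{-1})$ and $m'=O(k^{-1})$ at this point.
\end{Proposition}
{\noindent\bf Proof.} In the variable $e^x$ the equation \eqref{ode} has a regular singular point at the origin, with exponents $\pm k$. Its Frobenius solutions are $e^{kx}$ and $e^{-kx}$ times power series in $e^x$ with constant term $1$. They are holomorphic in $k$ for $\im k>0$. The first equals $Y_-$ for $\re k>0$. The second equals $J_-$ for $\re k<0$, hence everywhere. This proves the first claim.

For $x$ in the closed first quadrant with $|x|\ge4$, solve by iteration
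$$
m(x)=1+\int\limits_0^{i\infty}\frac{e^{2k\xi}-1}{2k}\,(Vm)(x+\xi)\,d\xi.
$$
Here $|e^{2k\xi}|\le1$ whenever $\im k>0$. So the iterations converge, $e^{kx}m$ is a solution of \eqref{ode} holomorphic in $\im k>0$, and $m=1+O(k^{-1})$ for large $k$, uniformly in $x$. If also $\re k<0$, then $|e^{2k\xi}|\le1$ for all $\xi$ in the first quadrant. Since $V=O(x^{-2})$, the ray of integration can then be turned to $\RR_+$, and thus $e^{kx}m=J_+$. By analyticity this holds for all $\im k>0$. Finally,
$$
m'(x)=-\int\limits_0^{i\infty}e^{2k\xi}V(x+\xi)\,d\xi+O(k^{-1})=O(k^{-1})
$$
after an integration by parts.\qquad$\Box$

\subsection{Step 2. Passing the singularity}

Let $Q$ be either $V$ or $\tilde V$. We describe a solution of $y''=(k^2+Q)y$ by its {\it amplitudes} $(\alpha,\beta)$, defined by
$$
y=\alpha e^{kz}+\beta e^{-kz},\qquad y'=k(\alpha e^{kz}-\beta e^{-kz}).
$$
They satisfy the system
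\begin{equation}
\label{syst}
\begin{pmatrix}\alpha\\\beta\end{pmatrix}'=\frac{Q(z)}{2k}
\begin{pmatrix}1&e^{-2kz}\\-e^{2kz}&-1\end{pmatrix}
\begin{pmatrix}\alpha\\\beta\end{pmatrix}.
\end{equation}
Let $T=T[Q]$ be the matrix which carries the amplitudes from the beginning of $\gamma$ to its end. The exponentials $e^{\pm2kz}$ are bounded on $\gamma$, uniformly for $k\in\Pi$.

\begin{Proposition}
\label{prT}
The matrix $T$ is bounded in $\Pi$. In the case \eqref{typeA},
$$
T_{11}=1+O(k^{-1/2}),\qquad T_{21}=-2i\cos\pi\nu+O(k^{-1/2}).
$$
In the case \eqref{typeB}, with $\epsilon=a\sqrt{2\pi/k}$,
$$
T_{11}=1+O(k^{-1}),\qquad T_{21}=2i\epsilon(1-\epsilon)+O(k^{-3/2}).
$$
\end{Proposition}
{\noindent\bf Proof.} In the case \eqref{typeA} put $Q_0=(\nu^2-1/4)z^{-2}$. Then
$$
\frac1{|k|}\int\limits_\gamma(|Q|+|Q_0|)\,|dz|=O(1),\qquad
\frac1{|k|}\int\limits_\gamma|Q-Q_0|\,|dz|=O(k^{-1/2}).
$$
By the Gronwall inequality both transfer matrices are bounded, and $T[Q]=T[Q_0]+O(k^{-1/2})$.

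With $\zeta=kz$, the equation for $Q_0$ has the solution
$$
y=-i\sqrt{2\zeta/\pi}\,K_\nu(e^{-i\pi}\zeta)
=-i\sqrt{2\zeta/\pi}\,\bigl(2\cos\pi\nu\,K_\nu(\zeta)-K_\nu(e^{i\pi}\zeta)\bigr),
$$
where $K_\nu$ is the Macdonald function. Recall that $K_\nu(\zeta)=\sqrt{\pi/(2\zeta)}\,e^{-\zeta}(1+O(\zeta^{-1}))$ for $|\arg\zeta|\le\pi$, and that this formula may be differentiated \cite[Ch.~7]{Olver}. At the beginning of $\gamma$, where $\arg\zeta$ is close to $\pi/2$, the first expression gives the amplitudes $(1,0)+O(k^{-1})$. At the end, where $\arg\zeta$ is close to $-\pi/2$, the second gives $(1,-2i\cos\pi\nu)+O(k^{-1})$. The first pair of formulas follows.

In the case \eqref{typeB} we have $\int_\gamma|Q|\,|dz|=O(k^{1/2})$. So the terms of order $\ge j$ in the iteration series for \eqref{syst} contribute $O(k^{-j/2})$, and $T$ is bounded. Integrating along $\gamma$,
\begin{equation}
\label{prim}
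\int\limits_{i\pi}^zQ=-2az^{-1/2}+O(1),\qquad\int\limits_z^{-i\pi}Q=2az^{-1/2}+O(1).
\end{equation}
In particular $\int_\gamma Q\,dz=O(1)$, whence $T_{11}=1+O(k^{-1})$. Next,
\begin{multline*}
T_{21}=-\frac1{2k}\int\limits_\gamma Qe^{2kz}dz\\
+\frac1{4k^2}\iint Q(z_1)Q(z_2)\bigl(e^{2kz_2}-e^{2kz_1}\bigr)\,dz_2\,dz_1+O(k^{-3/2}),
\end{multline*}
where $z_2$ precedes $z_1$ on $\gamma$. Integration by parts shows that $\int_\gamma Q_1e^{2kz}dz=O(k^{-1/2})$. By \eqref{prim} the double integral equals
$$
\int\limits_\gamma Qe^{2kz}\bigl(4az^{-1/2}+O(1)\bigr)dz=4a^2\int\limits_\gamma z^{-2}e^{2kz}dz+O(k^{1/2}).
$$
Adding the rays $\pm i\pi+(-\infty,0]$ to $\gamma$ produces a Hankel loop, traversed clockwise. Hence for $\lambda=3/2$ and $\lambda=2$,
$$
\int\limits_\gamma z^{-\lambda}e^{2kz}dz=-\frac{2\pi i\,(2k)^{\lambda-1}}{\Gamma(\lambda)}+O(k^{-1}).
$$
Altogether $T_{21}=2ia\sqrt{2\pi/k}-4\pi ia^2/k+O(k^{-3/2})$, as claimed.\qquad$\Box$

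\subsection{Step 3. The overtones in terms of the Weyl solutions}

\begin{Proposition}
\label{prModes}
For large $n$ the disc $D_n$ contains exactly one quasinormal value $k_n$. After a normalization,
$$
\Psi_n=\Phi_-(k_n)+c_n\Phi_+(k_n),\qquad c_n\ne0,\qquad\lim_{n\to\infty}\frac{c_{n+1}}{c_n}=-1.
$$
\end{Proposition}
{\noindent\bf Proof.} By Lemma \ref{lmWeyl} there are multiples of the Weyl solutions, holomorphic in $k\in\Pi$,
\begin{equation}
\label{hat}
\hat Y_\pm=e^{\pm i\pi k}(1+O(k^{-1}))\,Y_\pm,
\end{equation}
such that at $x=0$ the amplitudes of $\hat Y_-$ are $(1,O(k^{-2}))$ and those of $\hat Y_+$ are $(O(k^{-2}),1)$. Thus the coordinates of a solution in the basis $\hat Y_-,\hat Y_+$ are obtained from its amplitudes at $x=0$ by a matrix $I+O(k^{-2})$.

In the $x$-plane the path $\gamma$ leads from $2\pi i$ to $0$ within the closed first quadrant. By Proposition \ref{prJ}, the amplitudes of $J_+$ at its beginning are proportional to $(1,O(k^{-2}))$. Therefore $J_+$ is a non-zero multiple of
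\begin{equation}
\label{sigma1}
\hat Y_-+\sigma_1\hat Y_+,\qquad\sigma_1=T_{21}[V]/T_{11}[V]+O(k^{-2}).
\end{equation}

The rotated path $e^{-i\pi}\gamma$ leads from $x=0$ to $x=2\pi i$ within the closed left half-plane. The rotation interchanges $\alpha$ and $\beta$, so the transfer matrix along this path is $PT[\tilde V]P$, where $P$ is the permutation matrix. Hence $\mathcal M$ acts on the amplitudes at $x=0$ by the bounded matrix $\diag(q,q^{-1})PT[\tilde V]P$. Since $\mathcal M\hat Y_-=q\hat Y_-$ and $\det\mathcal M=1$, we obtain
\begin{equation}
\label{sigma2}
\mathcal M\hat Y_+=q^{-1}\hat Y_++q\sigma_2\hat Y_-,\qquad\sigma_2=T_{21}[\tilde V]+O(k^{-2}).
\end{equation}
The functions $\sigma_1,\sigma_2$ are holomorphic in $\Pi$.

The eigenvalues $q$ and $q^{-1}$ of $\mathcal M$ are distinct, and $J_-$ belongs to the second one. So $k$ is a quasinormal value exactly when the solution \eqref{sigma1} is an eigenvector with eigenvalue $q^{-1}$. By \eqref{sigma2} this means $q+q\sigma_1\sigma_2=q^{-1}$, that is,
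\begin{equation}
\label{quant}
e^{-4\pi ik}=1+\sigma_1\sigma_2.
\end{equation}

For $s\ne1$, Propositions \ref{prV} and \ref{prT} give $\sigma_{1,2}=-2i(-1)^\nu+O(k^{-1/2})$, and we choose the branch
$$
\ln(1+\sigma_1\sigma_2)=\ln3-i\pi+O(k^{-1/2}).
$$
For $s=1$ put $\eta=(L/2)\sqrt{\pi/k}$. Then $\epsilon=-i\eta$ for $V$ and $\epsilon=-\eta$ for $\tilde V$, so that
\begin{gather*}
\sigma_1=2\eta(1+i\eta)+O(k^{-3/2}),\qquad\sigma_2=-2i\eta(1+\eta)+O(k^{-3/2}),\\
\ln(1+\sigma_1\sigma_2)=-\frac{i\pi L^2}{k}+\frac{(1-i)\pi^{3/2}L^3}{2k^{3/2}}+O(k^{-2}).
\end{gather*}

In both cases $\overline{D_n}\subset\Pi$ for large $n$, since $\rho_n=o(\im\varkappa_n)$. By \eqref{kappa}, on $\overline{D_n}$ we have
$$
k-\frac n2-\frac i{4\pi}\ln(1+\sigma_1\sigma_2)=k-\varkappa_n+o(\rho_n).
$$
Equation \eqref{quant} says that twice the left-hand side is an integer, and in $D_n$ this integer can only be zero. By the Rouch\'e theorem there is exactly one root $k_n\in D_n$.

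Finally, \eqref{hat} and \eqref{sigma1} give the stated form of $\Psi_n$, with
$$
c_n=e^{2\pi ik_n}\sigma_1(k_n)(1+O(n^{-1}))\ne0.
$$
Here $\sigma_1(k_{n+1})/\sigma_1(k_n)\to1$ and $k_{n+1}-k_n\to1/2$, so $c_{n+1}/c_n\to-1$.\qquad$\Box$

\subsection{Step 4. The criterion for completeness}

\begin{Proposition}
\label{prSuff}
If \eqref{muntz} holds, the system $\{\Psi_n,\Psi_{n+1}\}_{n\in\mathcal N}$ is complete in $\HH$.
\end{Proposition}
{\noindent\bf Proof.} Let $f$ be orthogonal to the system, and let $\mathcal G_\pm$ be the functions \eqref{G}. By Lemma \ref{lmWeyl}, $\mathcal G_\pm(k)/k$ are bounded in $\re k>1$. By Proposition \ref{prModes},
\begin{equation}
\label{interp}
\mathcal G_-(k_j)+c_j\mathcal G_+(k_j)=0\qquad\text{for }j=n,\,n+1,\quad n\in\mathcal N.
\end{equation}

Suppose that neither function vanishes identically, and apply Lemma \ref{lmSlow} to both $\mathcal G_\pm(k)/k$. By \eqref{muntz} there are infinitely many $n\in\mathcal N$ for which $p=\lfloor n/2\rfloor$ lies in neither exceptional set. For these $n$ the functions $\mathcal G_\pm$ have no zeros in $K_p$, and $\mathcal F=-\mathcal G_-/\mathcal G_+$ satisfies $|\mathcal F'/\mathcal F-\tau|\le2$ there, with a real $\tau$ independent of $n$. For large $n$ the disc $K_p$ contains $k_n$ and $k_{n+1}$, so \eqref{interp} gives
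$$
\frac{c_{n+1}}{c_n}=\frac{\mathcal F(k_{n+1})}{\mathcal F(k_n)}=\exp\int\limits_{k_n}^{k_{n+1}}\frac{\mathcal F'}{\mathcal F}\,dk.
$$
As $k_{n+1}-k_n\to1/2$, the imaginary part of the integral is at most $1+o(1)<\pi/2$ in absolute value. Thus $\re(c_{n+1}/c_n)>0$ for infinitely many $n$, which contradicts Proposition \ref{prModes}.

So one of $\mathcal G_\pm$ is identically zero. Since $c_n\ne0$, the other vanishes at all $k_n$, $n\in\mathcal N$. By \eqref{muntz} these points violate the Blaschke condition, so it is identically zero too. Lemma \ref{lmKer} gives $f=0$.\qquad$\Box$

\begin{Proposition}
\label{prNec}
If the series in \eqref{muntz} converges, the system $\{\Psi_n,\Psi_{n+1}\}_{n\in\mathcal N}$ is not complete in $\HH$.
\end{Proposition}
{\noindent\bf Proof.} Let $\re k>0$. By \eqref{volt} and \eqref{mder}, as $x\to+\infty$ we have $m_-'\to0$ and $m_-\to B(k)$, where $B(k)=1+O(k^{-1})$ for large $k$. Consider a finite sum
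$$
\phi=\sum_ke^{-kt}\bigl(A_kY_-(x,k)+\tilde A_kY_+(x,k)\bigr).
$$
If $v=t+x\to+\infty$ with $u=t-x\ge u_0$ fixed, then $\phi_x-\phi_t\to2\sum A_kkB(k)e^{-ku}$. Lemma \ref{lmEn} with $g_1=h$, $g_2=\max\{h,v-x\}$ and the Fatou lemma yield
\begin{equation}
\label{rad}
2\int\limits_{u_0}^\infty\Bigl|\sum_kA_kkB(k)e^{-ku}\Bigr|^2du\le\mathcal E_h[\phi].
\end{equation}

Take a real $k_*>0$ with $B(k_*)\ne0$. If the system were complete, its linear combinations would approximate $\Phi_-(k_*)$. By \eqref{rad}, $e^{-k_*u}$ would then lie in the closed span in $L_2(u_0,\infty)$ of the functions $e^{-k_nu}$, $e^{-k_{n+1}u}$, $n\in\mathcal N$. But these exponents satisfy the Blaschke condition and differ from $k_*$. By the Paley--Wiener theorem, their Blaschke product times $e^{-ku_0}/(k+1)$ is the Laplace transform of a function in $L_2(u_0,\infty)$. This function annihilates all of the listed exponentials, but not $e^{-k_*u}$.\qquad$\Box$
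\bigskip

Propositions \ref{prModes}--\ref{prNec}, together with Lemma \ref{lmWeyl}, prove Theorem \ref{th}. For the Corollary, take for $\mathcal N$ all sufficiently large integers. Its first part then follows from Lemma \ref{lmEn} with $g_1=h$, $g_2=h+\tau$. A bounded functional as in its second part would vanish on a complete system, and hence everywhere.

%------------------------------------------------------------
\section{Annex}

The spherically symmetric scalar field, $s=\ell=0$, shows that the choice of the norm matters. Consider the Newman--Penrose constant \cite{NP}
$$
I(f)=\lim_{x\to+\infty}r^2(\phi_t+\phi_x)\big|_\Sigma=\lim_{x\to+\infty}r^2\bigl(f_0'+(1-h')f_1\bigr).
$$
Let $\re k>0$. For $\phi=e^{-kt}Y_-$ we have $\phi_t+\phi_x=e^{-k(t-x)}m_-'$. Since now $V=O(x^{-3})$, formula \eqref{mder} gives $m_-'=O(x^{-3})$, and $I(\Phi_-(k))=0$. For $\phi=e^{-kt}Y_+$ the same expression decays exponentially along $\Sigma$. So $I$ vanishes on every QNM, whereas $I(f)=-1$ for $f=(1/r,0)\in\HH$.

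Hence this pair is a limit of finite sums of overtones in the energy norm, by Theorem \ref{th}, but not in any norm in which $I$ is continuous.

\end{document}
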